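\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[]{Soliton resolution for the damped cubic Klein-Gordon equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
\begin{align*}
\partial_t^2u-\Delta u+2\alpha\partial_tu+u-u^3=0,\quad (t,x)\in\R\times\R^2,
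\end{align*}
with $\alpha>0$. We prove that every global solution decomposes, for all large times, into a fixed number of bound states, each of which stays in a fixed compact connected family. Their distances are at least $(\frac12-o(1))\log t$. No symmetry, size or nondegeneracy condition is imposed. The main step is to show that bound states of bounded energy are compact modulo translations.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting of the problem}
This paper concerns real solutions of
\begin{align}\label{DNKG}\tag{DNKG}
\partial_t^2u-\Delta u+2\alpha\partial_tu+u-u^3=0,\quad (t,x)\in\R\times\R^2,
\end{align}
where $\alpha>0$. Local well-posedness in $\mathcal H=H^1\times L^2$ is proved in \cite{BRS}. For $\vec u=(u,\partial_tu)$ we put
\begin{align*}
S(u)=\frac12\|u\|_{H^1}^2-\frac14\|u\|_{L^4}^4,\quad E(\vec u)=S(u)+\frac12\|\partial_tu\|_{L^2}^2,
\end{align*}
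so that $\frac{d}{dt}E(\vec u)=-2\alpha\|\partial_tu\|_{L^2}^2$. A \textit{bound state} is a nonzero real $H^1$ solution of
\begin{align}\label{ell}
-\Delta w+w-w^3=0.
\end{align}
The positive radial one is the ground state $Q$.

By a result of Feireisl \cite{F}, a bounded global solution splits into distant bound states along a sequence of times. The \textit{soliton resolution conjecture} asks for one decomposition that is valid for all large times. The first obstacle lies in \eqref{ell}. If a connected family of bound states could split into several distant ones, a solution could drift back and forth along it. Then even the number of solitons would depend on the sequence.

\subsection{Main results}
We first fix the translation parameter.

\begin{definition}
We write $\mathscr B\subset H^1(\R^2)$ for the set of bound states with $\int xw^2dx=0$. A \textit{family} is a connected component of $\mathscr B$.
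\end{definition}

\begin{theorem}\label{main}
Let $\vec u\in C([0,\infty);\mathcal H)$ solve \eqref{DNKG}. There exist $K\geq0$, families $\mathscr C_1,\dots,\mathscr C_K$, and $w_k(t)\in\mathscr C_k$, $z_k(t)\in\R^2$ such that
\begin{align}\label{res}
\lim_{t\to\infty}\Big(\Big\|u(t)-\sum_{k=1}^Kw_k(t)(\cdot-z_k(t))\Big\|_{H^1}+\|\partial_tu(t)\|_{L^2}\Big)=0.
\end{align}
If $K\leq1$, then $u(t)$ converges in $H^1$. If $K\geq2$, there is $C>0$ such that for large $t$,
\begin{align}\label{rates}
\min_{j\neq k}|z_j(t)-z_k(t)|\geq\frac12\log t-C\log\log t,\quad
E(\vec u(t))-\sum_{k=1}^KS(w_k(t))\leq\frac{C(\log t)^4}{t}.
\end{align}
\end{theorem}

The families are described by our second theorem.

\begin{theorem}\label{compact}
For every $C>0$, the set $\{w\in\mathscr B:S(w)\leq C\}$ is compact in $H^1$. It consists of finitely many families, and $S$ is constant on each of them. In particular, \eqref{ell} has only finitely many energy levels below $C$.
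\end{theorem}

\begin{remark}
Suppose that a family contains a state $w$ that is nondegenerate in the sense of \cite{CY}, meaning that the kernel of its linearized operator comes from translations and rotations. By the implicit function theorem, the family is then the set of rotations of $w$. In particular, $\{Q\}$ and $\{-Q\}$ are families. Hence convergence to a sum of $K$ ground states along one sequence of times implies convergence for all times. For \eqref{DNKG}, this answers the question in \cite[Remark 1.1]{I1}, and it extends the nonexistence theorem of \cite{I4} to the sequential definition of \cite{CD}.
\end{remark}

\begin{remark}
For $K\geq2$ we do not prove that $w_k(t)$ converges inside its family. For instance, the rotation angle of a nonradial profile is not controlled. The proof uses both the dimension two and the cubic power.
\end{remark}

Both theorems follow from a gradient inequality near arbitrary sums of bound states.

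\begin{theorem}\label{key}
Let $K\geq2$, let $w_1^0,\dots,w_K^0$ be bound states, and assume that
\begin{align*}
\Big\|u_n-\sum_{j=1}^Kw_j^0(\cdot-z_{j,n})\Big\|_{H^1}\to0,\quad D_n=\min_{i\neq j}|z_{i,n}-z_{j,n}|\to\infty.
\end{align*}
Put $\varepsilon_n=\|S'(u_n)\|_{H^{-1}}$ and $S_\infty=\sum_jS(w_j^0)$. There is $M>0$ such that for large $n$,
\begin{align}
\varepsilon_n&\geq D_n^{-M}e^{-2D_n},\label{key1}\\
|S(u_n)-S_\infty|&\leq M\varepsilon_n(\log\varepsilon_n)^2.\label{key2}
\end{align}
\end{theorem}

The forces between the bound states have size about $e^{-D}$, but they can cancel. For unknown and possibly degenerate states we cannot identify a leading term. We show instead that the terms of size $e^{-2D}$ cannot cancel to all orders in $1/D$. If they did, a certain formal power series would have a critical point with critical value zero (Section \ref{sec4}). This series diverges, and each derivation attached to its Stokes phenomenon gives a new identity at that point. One commutator of such derivations annihilates every term except a universal part of the quartic interaction, which it turns into a sum of squares (Section \ref{sec5}).

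\subsection{Previous results}
Resolution for all large times is due to Burq, Raugel and Schlag \cite{BRS} for radial solutions, and to C\^ote, Martel and Yuan \cite{CMY} in dimension one. Without symmetry, C\^ote and Yuan \cite{CY} treated a single bound state under assumptions on its kernel.

The remaining results concern ground states. Two solitons were classified in \cite{CMYZ}. C\^ote and Du \cite{CD} constructed symmetric multi-solitons and excluded those of one sign. Ishizuka classified three solitons in \cite{I1}, which is our starting point, and four solitons in \cite{I2,I3}. In \cite{I4} he dealt with the centered hexagon, where the leading forces cancel.

For \eqref{ell}, Weth \cite{We} excluded bound states near a sum of two opposite ground states. Musso, Pacard and Wei \cite{MPW} and Ao, Musso, Pacard and Wei \cite{AMPW} built bound states from arbitrarily distant copies of $\pm Q$. Theorem \ref{compact} shows that the number of copies must diverge in any such construction.

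The derivations in Section \ref{sec5} are versions of \'Ecalle's alien derivations \cite{Ec}, computed on thimbles as in Pham \cite{Ph}. The argument with logarithmic forms in Section \ref{sec4} is in the spirit of Ax \cite{Ax}, and Lemma \ref{deflate} adapts an idea of Wilkie \cite{Wi}. In Lemma \ref{amp} we use the parameter trick of \cite{An}. The dynamical arguments in Section \ref{sec6} go back to Cazenave \cite{Ca} and to Haraux and Jendoubi \cite{HJ}.

\subsection{Notation}
The products $\langle u,v\rangle=\int uv$ and $x\cdot y$ are bilinear, also for complex arguments. We write $K_n,I_n$ for the modified Bessel functions when the index is an integer, and $G=\frac1{2\pi}K_0(|x|)$ for the kernel of $(1-\Delta)^{-1}$. For $\theta,\delta\in\C$ we put
\begin{align*}
\xi(\theta)=(\cos\theta,\sin\theta),\quad e_\theta(x)=e^{\xi(\theta)\cdot x},\quad \kappa(\delta)=\frac{\delta}{\sin\delta}.
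\end{align*}
Thus $|\re\xi(\theta)|=\cosh\im\theta$. The letter $\eta$ denotes small positive constants, and $\R\{\cdot\}$ denotes convergent power series.

\section{Basic properties of the bound states}\label{sec2}

Fix a bound state $w^0$. Choose finitely many real $\phi_k\in C_c^\infty$, each a trigonometric polynomial in the polar angle, such that $Pu=(\langle u,\phi_k\rangle)_k$ is injective on the kernel of $1-\Delta-3(w^0)^2$. After multiplying $P$ by a small constant, $1-\Delta-3(w^0)^2+P^*P$ is invertible. For small complex $a$, the functional
\begin{align*}
S(u)+\tfrac12\big(P(u-w^0)-a\big)^2
\end{align*}
therefore has a unique critical point $w=w_a$ near $w^0$. This point and its critical value $\cE(a)$ are holomorphic in $a$. The bound states near $w^0$ are the $w_a$ with $a$ real and $\nabla\cE(a)=0$. We set
\begin{align*}
F=(1-\Delta)w,\quad \cV=3w^2-P^*P,\quad \cL=1-\Delta-\cV.
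\end{align*}
Outside a ball we have $F=w^3$. The usual decay estimates give $|w|+|\nabla w|\lesssim e^{-|x|}$, and $\cL$ is invertible with the weights $e^{\sigma|x|}$, $|\sigma|<1$.

The far field of $w$ is described by $A(\theta)=\langle F,e_\theta\rangle$. Indeed, for real $\vartheta$ and $\xi(\vartheta)\cdot x>0$ we have $G(x)=\frac1{4\pi}\int_\R e_{\vartheta+i\tau}(-x)d\tau$. Let $c=\cosh\tau_0\in(1,3)$. Cutting the integral at $|\tau|=\tau_0$ and convolving with $F$, we obtain on all of $\R^2$
\begin{align}\label{plane}
|w(x)-\tilde w(x)|\lesssim e^{-c\,\xi(\vartheta)\cdot x},\quad
\tilde w(x)=\frac1{4\pi}\int_{-\tau_0}^{\tau_0}A(\vartheta+i\tau)e_{\vartheta+i\tau}(-x)d\tau.
\end{align}
By Plancherel's theorem, the same bound holds for the $L^2$ norm on each line orthogonal to $\xi(\vartheta)$.

\begin{lemma}\label{entire}
We have $A(\theta)=\sum_{n\in\Z}A_ne^{in\theta}$ with $|A_n|\leq C^{|n|+1}/|n|!$, uniformly in $a$. Moreover, $A\not\equiv0$ for $a=0$.
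\end{lemma}
\begin{proof}
Let $w_n(r)$ and $F_n(r)$ be the angular Fourier coefficients. Fix a large $r_0$ and put $\omega_n(r)=K_n(r/2)/K_n(r_0/2)$ for $r\geq r_0$. On the $n$-th mode, $(1-\Delta)\omega_n=\frac34\omega_n$. By the maximum principle, $\omega_n$ decreases with $|n|$, and the exterior Dirichlet problem for $1-\Delta$ is solvable in the norm $\sum_n\sup_r|w_n|/\omega_n$.

Since $K_n$ is log-convex in $n$, the function $-K_n'/K_n=n/r+K_{n-1}/K_n$ is subadditive in $n\geq0$. Hence $\omega_n\omega_m\leq\omega_{n+m}$, and we have an algebra norm. As $\sum|w_n(r_0)|$ is small, a contraction argument and uniqueness for the exterior problem show that $w$ has finite norm.

Next, we use
\begin{align*}
K_n(r/2)=\frac12\Big(\frac4r\Big)^n\int_0^\infty\sigma^{n-1}e^{-\sigma-r^2/(16\sigma)}d\sigma,\quad
\frac{16}{25}\sigma+\frac{r^2}{16\sigma}\geq\frac25r.
\end{align*}
This gives $\omega_n\lesssim(r_1/r)^{|n|}e^{-2r/5}$ for some $r_1$. Thus $|F_n|\lesssim(r_1/r)^{|n|}e^{-6r/5}$ for $r\geq r_1$. The bound on $A_n=2\pi\int F_nI_nr\,dr$ follows from $I_n(r)\leq(r/2)^{|n|}e^r/|n|!$.

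If $A\equiv0$, then \eqref{plane} gives $|w^0|\lesssim e^{-2|x|}$. This is impossible, because a nonzero eigenfunction with eigenvalue $-1$ for a potential that is $o(|x|^{-1/2})$ does not belong to $e^{-\sigma|x|}L^2$ for any $\sigma>1$ \cite{FH}.
\end{proof}

We next study the quadratic quantities
\begin{align*}
J(k)=\int w^2e^{k\cdot x}dx,\quad R_2(\theta,\theta')=\langle\cV e_\theta,\cL^{-1}\cV e_{\theta'}\rangle-Pe_\theta\cdot Pe_{\theta'}.
\end{align*}
We call a function of $(a,\theta,\theta')$ \textit{regular} if it is $2\pi$-periodic in $\theta$ and in $\theta'$, and holomorphic for small $a$ and for $(\theta,\theta')$ near
\begin{align*}
\Sigma=\{\im\theta\,\im\theta'=0,\ \cosh\im\theta\leq3,\ \cosh\im\theta'\leq3\}.
\end{align*}

\begin{lemma}\label{amp}
The function $R_2$ is regular. There is a symmetric regular function $R_1$ such that for $\delta=\theta-\theta'\in(0,2\pi)$,
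\begin{align}\label{Jform}
J\big(\xi(\theta)+\xi(\theta')\big)=\frac1{4\pi}A(\theta)A(\theta')\frac{\pi-\delta}{\sin\delta}+R_1(\theta,\theta').
\end{align}
\end{lemma}
\begin{proof}
Put $c=\cosh\im\theta$, $c'=\cosh\im\theta'$ and $\Omega=\{c<3,\ c'<3,\ c+c'<4\}$. We have $|\cV e_\theta|\lesssim e^{(c-2)|x|}$, so the weighted bounds for $\cL^{-1}$ show that $R_2$ is holomorphic on $\Omega$.

For $k=\xi(\theta)+\xi(\theta')$ we write
\begin{align*}
J(k)=\iint F(x)F(x')J_0\,dxdx',\quad J_0=\int G(X-x)G(X-x')e^{k\cdot X}dX.
\end{align*}
For $Y=-|Y|\xi(\vartheta)$, define
\begin{align*}
\Phi_\theta(Y)=\int_\R e_{\vartheta+i\tau}(Y)\cot\frac{\vartheta+i\tau-\theta}2\,d\tau.
\end{align*}
Suppose that $k$ is nearly parallel to $x'-x$. We express $J_0$ as a Fourier integral and take residues in that direction. With $\delta\in(0,2\pi)$, the identity
\begin{align*}
\frac{\sin\delta}{1-(k-\xi(\sigma))^2}=-\frac14\Big(\cot\frac{\sigma-\theta}2-\cot\frac{\sigma-\theta'}2\Big)
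\end{align*}
then gives
\begin{align*}
J_0\sin\delta=-\frac1{16\pi}\Big\{e^{k\cdot x'}(\Phi_\theta-\Phi_{\theta'})(x-x')+e^{k\cdot x}(\Phi_\theta-\Phi_{\theta'})(x'-x)\Big\}.
\end{align*}
When $\theta$ crosses the line of integration from left to right, the continuation of $\Phi_\theta(Y)$ gains $4\pi e_\theta(Y)$. Hence $J_0\sin\delta$ is entire in $(\theta,\theta')$, and it gains $-\frac14(e_\theta(x)e_{\theta'}(x')+e_{\theta'}(x)e_\theta(x'))$ under $\theta\mapsto\theta+2\pi$. Up to polynomial factors and an integrable singularity at $x=x'$, it is bounded by
\begin{align*}
|e_\theta(x)e_{\theta'}(x')|+|e_{\theta'}(x)e_\theta(x')|+(|e^{k\cdot x}|+|e^{k\cdot x'}|)e^{-|x-x'|}.
\end{align*}
Since $|F|\lesssim e^{-3|x|}$, the function
\begin{align*}
J\sin\delta-\frac{\pi-\delta}{4\pi}A(\theta)A(\theta')
\end{align*}
is holomorphic on $\Omega$ and periodic in each variable. It vanishes for $\delta=\pi$. It is antisymmetric, because $(\theta'+2\pi,\theta)$ gives the same $k$, so it also vanishes for $\delta=0$. Dividing by $\sin\delta$, we obtain $R_1$ on $\Omega$.

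It remains to pass the points of $\Sigma$ with $c=3$ or $c'=3$. Rotate the $\phi_k$ by an angle $\psi$, keeping the vector $Pw^0$ fixed. The equation for $w$ is holomorphic in $\psi$, so the arguments above apply for small complex $\psi$. For real $\psi$ the solution is the rotated $w_a$, and $R_j(\theta,\theta')$ becomes $R_j(\theta-\psi,\theta'-\psi)$. Hence $R_j$ extends to the translates of $\Omega$ by $(\psi,\psi)$. These cover $\Sigma$, since such a translation changes $c=3$ to first order and $c'=1$ only to second order.
\end{proof}

\section{Interaction of $K$ bound states}\label{sec3}

We now work in the setting of Theorem \ref{key}, and we often omit $n$. It suffices to prove the theorem along a subsequence of any given subsequence.

\subsection{The reduced energy}
We apply Section \ref{sec2} to each $w_j^0$ and translate the resulting objects to $z_j$, except for $A_j$, $J_j$ and the regular functions. For $a=(a_j)$ small and $z=(z_j)$ well separated, consider
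\begin{align*}
\tilde S(u)=S(u)+\frac12\sum_j|P_j(u-w_j^0)-a_j|^2.
\end{align*}
Its Hessian at $\sum w_j$ is uniformly invertible, by localization near each center. So $\tilde S$ has a unique critical point near $\sum w_j$. The critical value $V(a,z)$ has bounded derivatives of every order.

Take $z=z_n$ and $a_j=P_j(u_n-w_j^0)\to0$. The penalty vanishes to second order at $u_n$, so $u_n$ lies within $O(\varepsilon_n)$ of the critical point. Therefore
\begin{align}\label{red}
|\nabla V(a_n,z_n)|\lesssim\varepsilon_n,\quad |V(a_n,z_n)-S(u_n)|\lesssim\varepsilon_n^2.
\end{align}

Along a subsequence, each ratio $(z_j-z_i)/D$ converges or tends to infinity. In the first case we call $e=(i,j)$ an \textit{edge}, and we write
\begin{align*}
Z_e=\frac{z_j-z_i}D\to Z_e^0=|Z_e^0|\xi(\vartheta_e),\quad r_e=D|Z_e|,\quad h_e=e^{-r_e}.
\end{align*}
We orient the edges so that $\vartheta_e\in[0,\pi)$. The $Z_e$ are linear functions of the rescaled positions $Z$ relative to one center in each connected group. An edge is \textit{short} if $|Z_e^0|=1$. Two short edges $(i,j)$ and $(j,k)$ are \textit{consecutive} if they have the same direction. We may assume that $r_{e_0}=D$ along the sequence for a fixed edge $e_0$. Finally, we put $\cE(a)=\sum_j(\cE_j(a_j)-\cE_j(0))$ and
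\begin{align*}
\varphi_e(\theta)=|Z_e|-\xi(\theta)\cdot Z_e,\quad U_e(\theta)=A_i(\theta)A_j(\theta+\pi)e^{D\varphi_e(\theta)}.
\end{align*}

\subsection{Expansion to second order}
Below, $\theta=\vartheta_e+i\tau$ and $\theta'=\vartheta_{e'}+i\tau'$.

\begin{lemma}\label{expand}
In $C^1$ on a ball of fixed radius around $(a_n,z_n)$, we have
\begin{align}\label{Vexp}
V-S_\infty=\cE(a)+\sum_eh_eI_e+\sum_{e,e'\ \mathrm{short}}h_eh_{e'}I_{ee'}+O(e^{-(2+\eta)D}),
\end{align}
where $I_e=-\frac1{4\pi}\int_\R U_e(\theta)d\tau$. Each $I_{ee'}$ is a real linear combination of integrals, over a small neighborhood of $\tau=0$ or $(\tau,\tau')=0$, of functions of the following types:
\begin{itemize}
\item[(a)] $U_e(\theta)^2$;
\item[(b)] $e^{D\varphi_e(\theta)+D\varphi_{e'}(\theta')}$ times a regular function;
\item[(c)] $U_e(\theta)U_{e'}(\theta')\dfrac{\theta-\theta'-l\pi}{\sin(\theta-\theta')}$, where $l\in\Z$ and $\vartheta_e\neq\vartheta_{e'}$;
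\item[(d)] $U_e(\theta)U_{e'}(\theta')\kappa(\theta-\theta')$, where $\vartheta_e=\vartheta_{e'}$.
\end{itemize}
These integrals are real for real parameters. If $\mathcal I_{ee'}$ denotes the integral of type \textup{(d)}, then the total contribution of this type to \eqref{Vexp} is
\begin{align}\label{dpart}
\frac3{(4\pi)^3}\Big(\sum_{e\ \mathrm{short}}h_e^2\mathcal I_{ee}-\sum_{e,e'\ \mathrm{consecutive}}h_eh_{e'}\mathcal I_{ee'}\Big),
\end{align}
where each consecutive pair is counted once.
\end{lemma}
\begin{proof}
All terms have bounded derivatives of every order. By interpolation, it suffices to prove the estimate in $C^0$. We call an error $O(e^{-(2+\eta)D})$ negligible.

Put $\psi_j=\sum_{i\neq j}w_i$. Then
\begin{align*}
-\tilde S'\Big(\sum w_j\Big)=\sum_j\cV_j\psi_j+6\sum_{i<j<k}w_iw_jw_k.
\end{align*}
We have $|\cV_j\psi_j|\lesssim e^{-D}e^{-|x-z_j|}$, and the last sum is $O(e^{-7D/5})$ in $L^2$. Thus the Hessian may be inverted separately near each $z_j$, with negligible error in the critical value. The integral of four different $w_j$ is also negligible, since $\sum|x-z_j|\geq(2+\eta)D$ for any four of the centers. We obtain, up to a negligible error,
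\begin{align*}
V-S_\infty&=\cE-\sum_{i<j}\langle F_j,w_i\rangle-\frac32\sum_{i<j}\int w_i^2w_j^2-3\sum_j\sum_{\substack{i<k\\ i,k\neq j}}\int w_j^2w_iw_k\\
&\quad+\frac12\sum_j\Big(|P_j\psi_j|^2-\langle\cV_j\psi_j,\cL_j^{-1}\cV_j\psi_j\rangle\Big).
\end{align*}
Only edges matter in the first sum, and only short edges in the others.

We insert \eqref{plane} with $\vartheta$ the limiting direction from $z_i$ to $z_j$. Reversing an edge amounts to replacing $\theta$ by $\theta+\pi$. With $c=5/2$, the first sum gives $\sum h_eI_e$, where Lemma \ref{entire} allows us to extend the integral to $\R$. With $c$ close to $1$, the last line gives terms of type (b), through $R_2$.

The same choice of $c$ is allowed in $\int w_j^2w_iw_k$, because two short edges at $j$ form an angle of at least $\pi/3$. By \eqref{Jform}, this integral gives a term of type (b) and a term of type (c) or (d). For consecutive edges, the reversal of $(k,j)$ turns $(\pi-\delta)/\sin\delta$ into $\kappa(\theta-\theta')$. This gives the second sum in \eqref{dpart}.

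It remains to consider a short edge $e=(i,j)$, say with $\vartheta_e=0$, and
\begin{align*}
\int w_i^2w_j^2=\frac1{(2\pi)^2}\int_{i\R^2}J_i(k)J_j(-k)e^{-k\cdot(z_j-z_i)}|dk|.
\end{align*}
We move $k_1$ to $\re k_1=2+\eta$. Center $w_i$ at the origin and use \eqref{plane} with $c=2$. The Laplace transform of $w_i^2-\tilde w_i^2\mathbf 1_{x_1>0}$ is holomorphic for $0<\re k_1<3$, with $L^2$ bounds on vertical planes. That of $\tilde w_i^2\mathbf 1_{x_1>0}$ is a Cauchy integral in $k_1$, with compactly supported density on the cut $k_1\geq(4-k_2^2)^{1/2}$. The same holds for $J_j(-k)$. Hence only a loop around the part of the cut near $k=(2,0)$ is not negligible.

There \eqref{Jform} reads
\begin{align*}
J=\frac{A(\theta)A(\theta')}{4\sin\delta}+H,\quad H=R_1-\frac1{4\pi}A(\theta)A(\theta')\kappa(\delta).
\end{align*}
The functions $A(\theta)A(\theta')$, $H$ and $\sin^2\delta$ are symmetric in $(\theta,\theta')$, hence holomorphic in $k$. So $H_iH_j$ contributes nothing. The product of the two singular parts has a simple pole at $k^2=4$, whose residue is of type (a).

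For the mixed products, $(\tau,\tau')$ parametrizes the two sides of the cut, with Jacobian $|\sin\delta|$. They contribute
\begin{align*}
\frac1{(4\pi)^2}\iint\Big(A_i(\theta)A_i(\theta')H_j(\theta+\pi,\theta'+\pi)+H_i(\theta,\theta')A_j(\theta+\pi)A_j(\theta'+\pi)\Big)e^{-k\cdot(z_j-z_i)}d\tau d\tau'.
\end{align*}
The sign can be checked by taking $J_j=1$, which must give $\tilde w_i(z_j)^2$. This is a term of type (b) plus $-2(4\pi)^{-3}h_e^2\mathcal I_{ee}$, and we obtain the first sum in \eqref{dpart}.
\end{proof}

\subsection{Estimate of the energy by its gradient}
We put $y=D^{-1/2}$ and use $(y,a,Z)$ as variables. By Laplace's method, $I_e$ and $I_{ee'}$ have asymptotic series in $y$ with coefficients analytic in $(a,Z)$, and these may be differentiated. Let $W_M$ be the right-hand side of \eqref{Vexp} without the error, with each $I_{ee'}$ truncated at order $y^M$.

Van den Dries and Speissegger \cite{DS} constructed a polynomially bounded o-minimal structure $\R_{\mathcal G}$ that contains the restricted analytic functions and the Borel sums of series that are $1$-summable in the positive direction. They also showed that it remains o-minimal when $\exp$ is added.

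By Lemma \ref{entire}, $h_eI_e=\sum_nc_nK_n(r_e)$ with $|c_n|\leq C^{|n|+1}/|n|!$. The recurrence $K_{n+1}=K_{n-1}+\frac{2n}rK_n$ turns this sum into a combination of $K_0(r_e)$ and $K_1(r_e)$ with coefficients analytic in $(y,a,Z)$. The functions $r^{1/2}e^rK_0(r)$ and $r^{1/2}e^rK_1(r)$ are such Borel sums in $1/r$. Hence \textit{$I_e$ is a $C^\infty$ germ at $(0,0,Z^0)$ that is definable in $\R_{\mathcal G}$.}

\begin{lemma}\label{loj}
For every $M$, we have $|V-S_\infty|\lesssim D^2\varepsilon_n+D^{-M}e^{-2D}$ at $(a_n,z_n)$.
\end{lemma}
\begin{proof}
The function $W_M$ is definable in $(\R_{\mathcal G},\exp)$ and tends to $0$ at $(0,0,Z^0)$. We claim that $|W_M|\leq|\nabla_{y,a,Z}W_M|$ near this point. Otherwise, curve selection gives a curve of finite length tending to it on which $|\nabla W_M|<|W_M|$. Then $\log|W_M|$ is bounded on the curve, which is absurd. Since $|\nabla_{y,a,Z}V|\lesssim D^{3/2}|\nabla V|$, the lemma follows from \eqref{red} and \eqref{Vexp}.
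\end{proof}

\section{Construction of a formal critical point}\label{sec4}

In this section and the next we suppose that \eqref{key1} fails. Along a subsequence we then have
\begin{align}\label{flat}
\varepsilon_n\leq D^{-M}e^{-2D}\quad\text{for every $M$ and all large $n$}.
\end{align}
A hat will denote the asymptotic series of an expression.

\begin{lemma}\label{formal}
There are an integer $N\geq1$, variables $v=(v_1,\dots,v_l)$ that include $a$ and $Z-Z^0$, and an expression
\begin{align*}
\cU=\cU_1+\sum_{e,e'\ \mathrm{short}}\bar h_e\bar h_{e'}I_{ee'},\quad D=s^{-2N},
\end{align*}
with the following properties.
\begin{enumerate}
\item The $\bar h_e$ belong to $\R\{s,v\}[1/s]$, and $\bar h_{e_0}$ is invertible in this ring.
\item $\cU_1$ is a linear combination, over this ring, of $1$, the $I_e$ and their $v$-derivatives.
\item $\hat\cU$ and $\partial_v\hat\cU$ vanish at some $\hat v\in s\R[[s]]^l$.
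\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Step 1. An ordered field.} Fix a nonprincipal ultrafilter, along which all limits and bounds are understood. Among the sequences $r_e$, choose a basis of their rational span modulo bounded sequences. Dividing it by an integer, we obtain $\rho_i\to\infty$ such that
\begin{align}\label{split}
r_e=b_e+\sum_in_{ei}\rho_i,\quad n_{ei}\in\Z,\quad b_e\to b_e^0.
\end{align}
Put $m_i=e^{-\rho_i}$, so that $h_e=e^{-b_e}\prod m_i^{n_{ei}}$, and put $h=h_{e_0}$. The vector $X=(y,a,Z-Z^0,b-b^0,m)$ tends to $0$ along the sequence.

The $C^\infty$ germs definable in $\R_{\mathcal G}$ are quasianalytic \cite{Mi}. They are closed under composition, implicit functions and division by a coordinate. By \cite{BM}, finitely many germs of such a class become monomials times units after finitely many blow-ups. We lift the sequence $X_n$ and take a chart centered at its limit. Then we replace each coordinate by $s$, $-s$ or $0$ according to its sign. This gives a formal arc in $\R[[s]]$ on which the given germs have the same signs as on $X_n$.

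An ultraproduct of these arcs, over all finite sets of germs, is a homomorphism from $\R[[X]]$ to an ordered field. It gives to the Taylor series of every definable germ $f$ the sign of $f(X_n)$. Let $\mathbb F$ be the fraction field of its image.

Let $W$ be the right-hand side of \eqref{Vexp} without the error, with $\hat I_e,\hat I_{ee'}$ in place of $I_e,I_{ee'}$. We regard it as a polynomial in the $h_e$ and put $\mu_e=h_e\partial_{h_e}W$. The \textit{total derivatives} of $W$ are
\begin{align*}
\partial W-\sum_e\mu_e\partial r_e,\quad\partial\in\{\partial_y,\partial_a,\partial_Z\}.
\end{align*}
By \eqref{red}, \eqref{flat} and Lemma \ref{loj}, the function $W_M$ and its gradient are $O(h^2y^{M-3})$ along the sequence. After clearing denominators, these are inequalities between definable germs of $X$. So they hold in $\mathbb F$, and so do \eqref{split} and $h_e\leq h$. Letting $M$ grow, we see that $W/h^2$ and the total derivatives divided by $h^2$ are \textit{flat}, that is, smaller in absolute value than every power of $y$. Also $h$ is flat.

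\textit{Step 2. Monomialization.} The elements of $\mathbb F$ that are bounded by a real number form a valuation ring with residue field $\R$. It dominates the image of $\R[[X]]$. We apply Hironaka's theorem \cite{Hi} to this complete local domain, localize at the center of the valuation, and complete.

We obtain positive infinitesimals $\pi_j\in\mathbb F$ and an embedding of $\mathbb F$ in the fraction field of $\R[[\pi]]$. In it, each of finitely many prescribed nonzero bounded elements is a monomial in $\pi$ times a unit. We prescribe the coordinates of $X$, the quotients $h_e/h$, and the flat elements of Step 1.

Let $\mathcal O=\R[[\pi]][1/y]$, and let $\mathfrak f$ be the ideal generated by the flat $\pi_j$. No flat $\pi_j$ divides $y$. We have $h\in\mathfrak f$, while $W$ and its total derivatives belong to $h^2\mathfrak f$.

\textit{Step 3. Additional equations.} Put $\gamma_i=\sum_en_{ei}\mu_e$. We write differential forms in the basis $d\log\pi_j$. The derivations $\pi_j\partial_{\pi_j}$ preserve $h^2\mathfrak f$. Hence the chain rule for $dW$ and \eqref{split} give
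\begin{align}\label{forms}
\sum_i\gamma_i\,(d\log m_i+d\rho_i)=0\pmod{h^2\mathfrak f}.
\end{align}
No nontrivial Laurent monomial in $m$ is a unit, by the choice of the $\rho_i$. So the exponent vectors of the $m_i$ are linearly independent. Since $\rho_i\in\mathcal O$, the form $\bigwedge_i(d\log m_i+d\rho_i)$ is a nonzero form with constant coefficients plus an exact form. The coefficients of an exact form have no $\pi^0$ term. Thus some maximal minor of the system \eqref{forms} has a nonzero $\pi^0$ term, and it does not belong to $\mathfrak f$.

We now substitute $\pi_j=\zeta$ for the flat $\pi_j$ and $\pi_j=c_js$ for the others. For generic $c_j>0$, the minor becomes a unit of $\R((s))[[\zeta]]$. After a change of the variable $s$ we have $y=s^N$. Let $\nu\geq1$ be the order of $h$ in $\zeta$. Then $W$, its total derivatives and, by Cramer's rule, all the $\gamma_i$ are $O(\zeta^{2\nu+1})$.

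\textit{Step 4. Extraction of one coefficient.} Write $m_i=\zeta^{k_i}\bar m_i$ with $\bar m_i$ a unit of $\R((s))[[\zeta]]$. Let $\Lambda$ be the space of vectors $(\mu_e')$ with $\sum_en_{ei}\mu_e'=0$ for all $i$. For $q=(a,Z,b,\bar m,\mu')$ with $\mu'\in\Lambda$, consider
\begin{align*}
\mathcal W(q)=W+\sum_e\mu_e'(b_e-r_e),\quad h_e=e^{-b_e}\prod_i(\zeta^{k_i}\bar m_i)^{n_{ei}}.
\end{align*}
We evaluate it at the series just obtained, with $\mu'$ the projection of $(\mu_e)$ to $\Lambda$. Then $\mathcal W$ and $\partial_q\mathcal W$ are $O(\zeta^{2\nu+1})$. Indeed, modulo this error, the derivatives in $(a,Z)$ are the total derivatives, those in $b$ are $\mu'-\mu$, and those in $\bar m_i$ are $\gamma_i/\bar m_i$. The derivatives in $\mu'$ vanish by \eqref{split}.

Let $\hat\cU(q_0,\dots,q_{2\nu})$ be the coefficient of $\zeta^{2\nu}$ in $\mathcal W(\sum q_j\zeta^j)$. Its derivative in $q_j$ is the coefficient of $\zeta^{2\nu-j}$ in $\partial_q\mathcal W$. So $\hat\cU$ and its gradient vanish at our point.

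Each component of this point has the form $s^k(c+v_i)$ with $v_i\in s\R[[s]]$. We take $k=0$ for the components $a,Z,b$ of $q_0$, and $c\neq0$ for its components $\bar m_i$. This defines the variables $v$. Every $h_e$ has order at least $\nu$ in $\zeta$. If $\bar h_e$ denotes its coefficient of $\zeta^\nu$, then $\cU$ has the stated form.
\end{proof}

\section{Nonexistence of the formal critical point}\label{sec5}

\subsection{Reduction to a nondegenerate system}
Let $\mathcal R$ be the polynomial algebra over $\R\{s,v\}[1/s]$ generated by the integrals in Lemma \ref{expand} and their $v$-derivatives.

\begin{lemma}\label{deflate}
We may choose $\hat v$ in Lemma \ref{formal} so that $\hat g(\hat v)=0$ and $\det\partial_v\hat g(\hat v)\neq0$ for some $g\in\mathcal R^l$.
\end{lemma}
\begin{proof}
Let $\mathfrak p=\{f\in\mathcal R:\hat f(\hat v)=0\}$. Choose $g_1,\dots,g_k\in\mathfrak p$ with independent gradients at $\hat v$ and with $k$ maximal. After relabeling, $\{\hat g_1=\dots=\hat g_k=0\}$ is near $\hat v$ an analytic graph over $(v_{k+1},\dots,v_l)$, over the complete field $\R((s))$.

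For $f\in\mathfrak p$ and $j>k$, the Jacobian determinant of $(g_1,\dots,g_k,f)$ in $(v_1,\dots,v_k,v_j)$ belongs to $\mathfrak p$, by maximality. On the graph, it is a nonvanishing factor times the derivative of $\hat f$ in $v_j$. By induction, every $f\in\mathfrak p$ vanishes to infinite order on the graph, hence identically near $\hat v$. We move $\hat v$ along the graph so that each $\hat v_j$ with $j>k$ becomes a polynomial $p_j(s)$, and we put $g_j=v_j-p_j(s)$.
\end{proof}

\subsection{Stokes relations for the interaction integrals}
We now let $D$ be complex. We write $\lambda=e^{-i\pi}D$ on the Riemann surface of the logarithm, with $|\lambda|$ large and $|v|\leq|s|^{1/2}$. \textit{Exponentially small} means $O(e^{-\eta|\lambda|})$, locally uniformly in $\arg\lambda$. The sign $\equiv$ means equality up to $O(e^{-(2+\eta)|\lambda|})$ in a sector around $\arg\lambda=0$. We count the $I_e$ among the integrals of type (a).

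Each integrand is a holomorphic amplitude times $e^{-\lambda\varphi}$. Let $\varphi^0$ be its phase at $v=0$. On compact sets, $e^{-\lambda\varphi}=e^{-\lambda\varphi^0+o(|\lambda|)}$. A \textit{symbol} is such an integrand together with a nondegenerate critical point of $\varphi^0$. The critical value $\omega$ is its \textit{level}, and the number of integration variables is its \textit{dimension}. Its \textit{thimble} of angle $\beta$ is the steepest descent chain from the critical point on which $\varphi^0\in\omega+e^{i\beta}[0,\infty)$, oriented continuously in $\beta$.

A \textit{local value} of a symbol, for $|\arg\lambda+\beta|<\pi/2$, is $e^{\omega\lambda}$ times the integral over a short piece of this thimble. It is bounded by $e^{o(|\lambda|)}$, and two local values differ by an exponentially small term. One turn of $\lambda$ multiplies it by $(-1)^{\dim}$. We write $\Pi$ for multiplication of each symbol by this sign. Up to a constant depending only on the dimension, the integrals in Lemma \ref{expand} are local values at $\arg D=0$ of symbols of level $0$.

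For small $\beta\neq0$, the \textit{lateral value} $[f]_\beta$ of a symbol $f$ is defined in the same way, but the thimble is cut at $|\varphi^0-\omega|=L$, where $L$ is slightly larger than $2$. The symbols of type (b) and level $4$ are called \textit{terminal}. For them, $[f]_\beta$ denotes a local value.

\begin{lemma}\label{stokes}
There is a collection of symbols, containing those of Lemma \ref{expand}, with the following properties. There are finitely many linear operators $\fS_\omega$, $0<\omega\leq2$, on its span, raising the level by $\omega$, such that for small $\beta>0$ and every nonterminal symbol $f$,
\begin{align}\label{jump}
[f]_{\pm2\beta}\equiv[f]_{\pm\beta},\quad [f]_\beta\equiv[f]_{-\beta}+\sum_\omega e^{-\omega\lambda}[\fS_\omega f]_{-\beta}.
\end{align}
On type \textup{(b)}, only $\fS_2$ is nonzero. Define
\begin{align*}
\fS=1+\sum_\omega e^{-\omega\lambda}\fS_\omega,\quad\log\fS=\sum_\omega e^{-\omega\lambda}\cD_\omega,\quad\cD=\cD_2,\quad\cD'=\Pi\cD\Pi,
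\end{align*}
where exponents $\omega>2$ are discarded. Then $[\cD,\cD']$ annihilates the symbols of level $0$ and types \textup{(a), (b), (c)}. It maps the symbol of $\mathcal I_{ee'}$ to $-16i\pi^2\mathcal B_{ee'}$, where $\mathcal B_{ee'}$ is the symbol of dimension one and level $4$ with integrand $U_e(\theta)U_{e'}(\theta)$ at $\theta=\vartheta_e+\pi$.
\end{lemma}
\begin{proof}
All levels will be real. So the first relation in \eqref{jump} follows from Cauchy's theorem, provided that the thimbles lie where the amplitude is holomorphic.

\textit{Types \textup{(a)} and \textup{(b)}.} Take $\vartheta_e=0$. As $\beta\to\pm0$, the thimble through $0$ tends to the broken line $\Gamma^\pm$ from $-\pi\mp i\infty$ through $-\pi$ and $\pi$ to $\pi\pm i\infty$. The thimble through $\pi$ tends to the upward line $\Gamma_1=\pi+i\R$, and it has no jump. We have $\Gamma^+-\Gamma^-=\Gamma_1+(\Gamma_1-2\pi)$. This proves \eqref{jump} for type (a), whose amplitudes are entire.

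For type (b) we take products of these thimbles, of levels $0$, $2$ and $4$. On the limiting lines through $\pm\pi$, the phase equals $1+\cosh\im\theta$. So the cut thimbles of levels $0$ and $2$, and the deformations between them, stay near $\Sigma$. This proves \eqref{jump} for type (b). Within each integrand all symbols have the same dimension, so $\cD'=\cD$.

\textit{Type \textup{(c)}.} The amplitude is holomorphic off the polar lines $\theta-\theta'\in\pi\Z$, where it has at most simple poles. The critical points of $\varphi^0$ lie off these lines and have levels $0,2,4$. The restrictions of $\varphi^0$ to the lines have nondegenerate critical points of levels $2\pm|Z_e^0\pm Z_{e'}^0|$. These differ from $0,2,4$, because $Z_e^0\neq\pm Z_{e'}^0$.

In the variables $(e^{i\theta},e^{i\theta'})$, the fibers of $\varphi^0$ are curves in $\mathbb P^1\times\mathbb P^1$ through the four corners. They are smooth there, with fixed tangents that differ from those of the polar curves. Hence $\varphi^0$ is a locally trivial fibration of the complement of the polar lines away from the levels listed above, and nothing degenerates at infinity.

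By Picard--Lefschetz theory \cite{Ph} and Leray's residue sequence, the relative homology of this complement has a basis consisting of the two-dimensional thimbles and the tubes around the thimbles in the polar lines. When $\beta$ crosses $0$, a basis element changes by a finite integer combination of basis elements of higher level. The integral over a tube is a one-dimensional integral of the residue, which we add to the symbols. This gives \eqref{jump}. The symbols of levels $0,2,4$ all have dimension two. So $\cD'=\cD$ on levels $0$ and $2$, and the commutator vanishes on level $0$.

\textit{Type \textup{(d)}.} Take $\vartheta_e=0$. By polarization it suffices to treat $U(\theta)U(\theta')$, where $U$ is a linear combination of $U_e$ and $U_{e'}$. By Lemma \ref{entire}, the integrals over the whole thimbles converge, and the cut changes them only by an error allowed in \eqref{jump}. So we may compute for real $\lambda$ and then continue analytically. We abbreviate $UU'=U(\theta)U(\theta')d\theta d\theta'$ and put
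\begin{align*}
\mathcal I^\pm&=\int_{\Gamma^\pm}\int_{\Gamma^\pm}\kappa(\theta-\theta')UU',&
\mathcal X^\pm&=\int_{\theta\in\Gamma_1}\int_{\theta'\in\Gamma^\pm}\kappa(\theta-\theta'-\pi)UU',\\
\mathcal I_1&=\int_{\Gamma_1}\int_{\Gamma_1}\kappa(\theta-\theta')UU',&
\mathcal B&=\int_{\Gamma_1}U^2d\theta,\qquad\mathcal C=\int_{-\pi}^\pi U(\theta)U(\theta+\pi)d\theta.
\end{align*}
Here $\Gamma^\pm$ is understood as the limit of the lines with corners $\pi-\eta\pm i\eta$ and $-\pi+\eta\mp i\eta$. These contours, like the thimbles, avoid the poles. We also put
\begin{align*}
\mathcal Y=\int_{\theta\in\Gamma_1}\int_{-\pi}^\pi\kappa(\theta-\theta'-\pi)UU',\quad
\mathcal Z=\int_{\Gamma_1}\int_{\Gamma_1}\frac{\sigma-\sigma'}{i\sinh(\tau-\tau')}UU',
\end{align*}
where $\tau,\tau'$ are the imaginary parts of $\theta,\theta'$, and $\sigma,\sigma'$ are their signs.

The vertical part of $\Gamma^\pm$ is $\theta=\pm\sigma\pi+i\tau$, with orientation $\pm$, and $U$ is periodic. In $\mathcal I^+-\mathcal I^-$, the two products of a vertical and a horizontal part therefore give $-4\mathcal Y$. The product of the vertical parts gives $2\pi\mathcal Z$. On the product of the horizontal parts, the poles $\theta-\theta'=\pm\pi$ are passed on opposite sides, and Plemelj's formula gives $2i\pi^2\mathcal C$. Thus
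\begin{align*}
\mathcal I^+-\mathcal I^-=2i\pi^2\mathcal C-4\mathcal Y+2\pi\mathcal Z.
\end{align*}
In $\mathcal X^\pm$, the vertical part has the kernel
\begin{align*}
\mp\kappa(i(\tau-\tau'))+\frac{\pi\sigma'}{\sin(i(\tau-\tau')\pm\sigma'0)}.
\end{align*}
We apply Plemelj's formula and symmetrize the principal value. This gives
\begin{align*}
\mathcal X^\pm=\mathcal Y-\frac\pi2\mathcal Z\mp\mathcal I_1\pm i\pi^2\mathcal B.
\end{align*}
Combining the two formulas, we obtain
\begin{align*}
\mathcal I^+-\mathcal I^-=2i\pi^2\mathcal C-2(\mathcal X^++\mathcal X^-),\quad
\mathcal X^+-\mathcal X^-=-2\mathcal I_1+2i\pi^2\mathcal B.
\end{align*}

Now $\mathcal X$ is a symbol of level $2$ and dimension two. The symbols $\mathcal I_1$ and $\mathcal B$ have level $4$, dimensions two and one, and no jump. The phase $\varphi^0$ of $\mathcal C$ is identically $2$. We admit $\mathcal C$ as a symbol of level $2$, all of whose values are $e^{2\lambda}\mathcal C$, with $\Pi\mathcal C=\mathcal C$ and no jump. Then \eqref{jump} holds, with
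\begin{align*}
\cD\mathcal I=\cD'\mathcal I=2i\pi^2\mathcal C-4\mathcal X,\quad
\cD\mathcal X=-2\mathcal I_1+2i\pi^2\mathcal B,\quad
\cD'\mathcal X=-2\mathcal I_1-2i\pi^2\mathcal B.
\end{align*}
Hence $[\cD,\cD']\mathcal I=-16i\pi^2\mathcal B$.
\end{proof}

\subsection{Propagation of identities}
Let $\cA$ be the polynomial algebra over $\C\{s,v\}[1/s]$ generated by all symbols and their $v$-derivatives, with $\det\partial_vg$ inverted. For $j=0,2$, let $\cA_j$ be the subalgebra in which the symbols of type (b) have level at most $j$. Thus $\cU,g_i\in\cA_0$, and $\cA_2$ contains no terminal symbol.

We extend the values multiplicatively, and we extend $\fS$ as an algebra homomorphism that fixes the coefficients and commutes with $\partial_v$. Then the $\cD_\omega$ and $\cD'$ are derivations that commute with $\partial_v$.

In each sector we can solve $g=0$. To see this, write $v=p(s)+s^Mv'$, where $p$ is a long truncation of $\hat v$, and multiply $g$ by $s^{-M}$ times a truncation of $\partial_v\hat g(\hat v)^{-1}$. For large $M$ the result is $v'+O(s)$, whichever values of the symbols are used. It has a unique zero with $|v'|\leq1$, and the corresponding $v(s)$ is asymptotic to $\hat v$. An exponentially small change of $g$ moves this zero by a comparable amount, up to a power of $s$. Near this zero, \eqref{jump} holds for every $f\in\cA_2$.

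We call $f\in\cA$ \textit{null} if its local values at $v(s)$ are exponentially small in every direction. The null elements form an ideal.

The Ramis--Sibuya theorem \cite{LR} concerns holomorphic functions of polynomial growth on sectors covering a punctured disc. If they have exponentially small differences and zero asymptotic series, then they are exponentially small. One turn of $s$ is an even number of turns of $\lambda$, so the theorem applies to elements of $\mathcal R$. Hence
\begin{align}\label{Unull}
\cU\text{ and }\partial_v\cU\text{ are null}.
\end{align}
We modify the derivations so that they annihilate $g$:
\begin{align*}
\tilde\cD_\omega=\cD_\omega-\big((\partial_vg)^{-1}\cD_\omega g\big)\cdot\partial_v.
\end{align*}
We put $\tilde\cD=\tilde\cD_2$, and we define $\tilde\cD'$ from $\cD'$ in the same way. Both map $\cA_0$ into $\cA_2$. For $\omega<2$, the derivation $\tilde\cD_\omega$ preserves $\cA_2$.

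\begin{lemma}\label{transfer}
If $f\in\cA_2$ is null, then $\tilde\cD f$ and $\tilde\cD'f$ are null.
\end{lemma}
\begin{proof}
Let $v_\beta$ be the zero of $[g]_\beta$, and put $T_\beta f=[f]_\beta(v_\beta)$. We use the Phragm\'en--Lindel\"of indicator $\chi(\phi)=\limsup r^{-1}\log|T_\beta f(re^{i\phi})|$; see \cite{Le}. It is either identically $-\infty$, or finite with $\chi''+\chi\geq0$. We draw two conclusions.

(i) \textit{An element of $\cA$ that is exponentially small on one ray is null.} Indeed, $\chi\leq0$, so $\chi$ is convex. If it is negative at one point, it is negative on the whole open sector. We then pass from each sector to the next.

(ii) \textit{If $f\in\cA_2$ is null, then $T_\beta f\equiv0$.} Indeed, $T_\beta f\equiv T_{2\beta}f$ by \eqref{jump}. If $\chi(0)\geq-2$, the two indicators agree near $0$. They glue to a negative solution of $\chi''+\chi\geq0$ on an interval of length $\pi+|\beta|$. This contradicts the inequality $\chi(\phi)+\chi(\phi+\pi)\geq0$.

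Now put
\begin{align*}
\tilde\fS=\exp\sum_\omega e^{-\omega\lambda}\tilde\cD_\omega=\sum_{0\leq\omega\leq2}e^{-\omega\lambda}\tilde\fS_\omega,
\end{align*}
again discarding exponents larger than $2$. We have $\tilde\cD_\omega f=\cD_\omega f+\partial_vf\cdot\tilde\cD_\omega v$, and $\cD_\omega$ commutes with $\partial_v$. Exponentiating this chain rule gives $\tilde\fS f=(\fS f)(\tilde\fS v)$, where the right-hand side is a finite Taylor expansion at $v$.

Since $\tilde\fS g=g$, the relations \eqref{jump} show that $\sum e^{-\omega\lambda}T_{-\beta}\tilde\fS_\omega v$ is a zero of $[g]_\beta$ in the sense of $\equiv$. So it agrees with $v_\beta$ in that sense. Therefore, for $f\in\cA_2$,
\begin{align*}
T_\beta f\equiv\sum_{0\leq\omega\leq2}e^{-\omega\lambda}T_{-\beta}\tilde\fS_\omega f.
\end{align*}

Let $f$ be null. We show by induction on $\omega$ that $\tilde\fS_\omega f$ is null. The left-hand side and the terms with smaller exponents are $\equiv0$ by (ii). Hence $T_{-\beta}\tilde\fS_\omega f$ is exponentially small for $\lambda>0$, and (i) applies. Taking the logarithm of $\tilde\fS$, we see that $\tilde\cD f$ is null.

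Near $\arg\lambda=2\pi$, the local values of a symbol $f$ are those of $\Pi f$ near $\arg\lambda=0$. So \eqref{jump} holds there with $\Pi\fS_\omega\Pi$ in place of $\fS_\omega$. The same argument on that sheet shows that $\tilde\cD'f$ is null.
\end{proof}

\subsection{Proof of Theorem \ref{key}}
\begin{proof}[Proof of Theorem \ref{key}]
Assume \eqref{flat}. By \eqref{Unull} and two applications of Lemma \ref{transfer}, $[\tilde\cD,\tilde\cD']\cU$ is null. This commutator differs from $[\cD,\cD']$ by a combination of the $\partial_{v_i}$ with coefficients in $\cA$. Using \eqref{Unull} again, we find that $[\cD,\cD']\cU$ is null. By \eqref{dpart} and Lemma \ref{stokes}, this means that
\begin{align}\label{final}
\sum_{e\ \mathrm{short}}\bar h_e^2\mathcal B_{ee}-\sum_{e,e'\ \mathrm{consecutive}}\bar h_e\bar h_{e'}\mathcal B_{ee'}\quad\text{is null}.
\end{align}

We evaluate \eqref{final} for $s>0$, that is, for $\arg D=0$. There we may use the original integrals in $g$, so $v(s)$ is real. The thimble of $\mathcal B_{ee'}$ is now horizontal. Up to a common sign, its local value is
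\begin{align*}
e^{-4D}\int_{|\theta-\vartheta_e-\pi|<\eta}U_e(\theta)U_{e'}(\theta)d\theta,
\end{align*}
with $\theta$ and $U_e(\theta)$ real. Consecutive edges form disjoint finite paths. On a path $e_1,\dots,e_k$, with $Y_i=\bar h_{e_i}U_{e_i}(\theta)$, the integrand of \eqref{final} is
\begin{align*}
\sum_{i=1}^kY_i^2-\sum_{i=1}^{k-1}Y_iY_{i+1}=\frac12\Big(Y_1^2+\sum_{i=1}^{k-1}(Y_i-Y_{i+1})^2+Y_k^2\Big)\gtrsim\sum_{i=1}^kY_i^2.
\end{align*}
Hence $e^{-4D}\bar h_{e_0}^2\int U_{e_0}^2d\theta$ is exponentially small.

On the other hand, $|\bar h_{e_0}|$ is comparable to a power of $s$. By Lemma \ref{entire}, the amplitude of $U_{e_0}$ converges to a nonzero analytic function. Its phase converges to $1-\cos(\theta-\vartheta_{e_0})$, whose value at $\vartheta_{e_0}+\pi$ is $2$. So $\int U_{e_0}^2d\theta\geq e^{(4-o(1))D}$. This contradiction proves \eqref{key1}.

If $D\leq2|\log\varepsilon_n|$, then \eqref{key2} follows from \eqref{red}, Lemma \ref{loj} and \eqref{key1}. Otherwise \eqref{Vexp} gives $V-S_\infty=\cE(a)+O(\varepsilon_n)$ in $C^1$. Then \eqref{key2} follows from the \L ojasiewicz inequality $|\cE|\leq|\nabla\cE|$.
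\end{proof}

\section{Global dynamics}\label{sec6}

We use the standard decomposition of Palais--Smale sequences \cite{BC,L}. If $u_n$ is bounded in $H^1$ and $S'(u_n)\to0$ in $H^{-1}$, then a subsequence is, up to $o(1)$ in $H^1$, a sum of $K\geq0$ translates of bound states whose distances diverge. Moreover, $S(u_n)$ tends to the sum of their energies.

\subsection{Proof of Theorem \ref{compact}}
\begin{proof}[Proof of Theorem \ref{compact}]
A bound state satisfies $4S(w)=\|w\|_{H^1}^2\gtrsim1$. So we may apply the decomposition to any sequence in $\mathscr B$ with bounded energy, and $K\geq1$. Since $\varepsilon_n=0$, \eqref{key1} forces $K=1$. The sequence thus converges after translations. It then has uniform exponential decay, so the translations converge as well. This proves the compactness.

By Section \ref{sec2}, $\mathscr B$ is locally homeomorphic to a real analytic subset of $\{\nabla\cE=0\}$. Hence $\mathscr B$ is locally connected and $S$ is locally constant on it. The remaining assertions follow.
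\end{proof}

\subsection{Boundedness of global solutions}
The following lemma is essentially known; see \cite{Ca,CMY,CY}.

\begin{lemma}\label{bounded}
A global solution is bounded in $\mathcal H$, and
\begin{align*}
\mathcal N(t)=\|\partial_tu(t)\|_{L^2}+\|S'(u(t))\|_{H^{-1}}\to0.
\end{align*}
\end{lemma}
\begin{proof}
Put $\Psi=\frac12\|u\|_{L^2}^2+\alpha\int_0^t\|u\|_{L^2}^2$ and $E_0=E(\vec u(0))$. Then
\begin{align*}
\Psi''=3\|\partial_tu\|_{L^2}^2+\|u\|_{H^1}^2-4E(\vec u)\geq\eta|\Psi'|-4E_0.
\end{align*}
So $\Psi'$ is either bounded or grows exponentially. By the Cauchy--Schwarz inequality and the energy identity,
\begin{align*}
\big(\Psi'-\alpha\|u(0)\|_{L^2}^2\big)^2\leq2\Psi\Big(\|\partial_tu\|_{L^2}^2+2\alpha\int_0^t\|\partial_tu\|_{L^2}^2\Big)\leq\frac23\Psi(\Psi''+4E_0).
\end{align*}
In the second case, $\Psi^{-1/3}$ would be eventually concave, positive and convergent to $0$, which is impossible. Thus $\Psi'$ is bounded.

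It follows that $E(\vec u)\geq0$, that $\int_t^{t+1}\|\vec u\|_{\mathcal H}^2\lesssim1$, and hence that $\|u\|_{L^2}\lesssim1$. Since $\|u\|_{L^6}^3\lesssim\|u\|_{L^2}\|\nabla u\|_{L^2}^2$, we have $\frac d{dt}\|\vec u\|_{\mathcal H}^2\lesssim\|\vec u\|_{\mathcal H}^3$. Gronwall's inequality on unit intervals gives the bound.

Finally, $(\partial_tu,\partial_t^2u)$ solves the linear damped equation in $L^2\times H^{-1}$ with source $3u^2\partial_tu\in L^2_tH^{-1}$. The linear flow decays exponentially, so this pair tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathscr B_0$ be the compact set $\{w\in\mathscr B:S(w)\leq E(\vec u(0))\}$. By Lemma \ref{bounded}, $u(t)$ lies within $o(1)$ of a sum of translates of elements of $\mathscr B_0$, whose minimal distance $D(t)$ tends to infinity.

Suppose that two such sums are $o(1)$ apart in $L^2$. Taking weak limits around each center and using the compactness of $\mathscr B_0$, we see that they have the same number of terms. After a permutation, their profiles and centers are also $o(1)$ apart. The finitely many families in $\mathscr B_0$ lie at positive distance from each other. So, for large $t$, the list of families in the decomposition is locally constant in $t$, hence constant. This proves \eqref{res}, and $E(\vec u(t))$ decreases to $S_\infty=\sum S(w_k(t))$.

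For small $\eta>0$, we put
\begin{align*}
H=E(\vec u)-S_\infty+\eta\,(S'(u),\partial_tu)_{H^{-1}}.
\end{align*}
We have $\partial_t^2u=-S'(u)-2\alpha\partial_tu$, and $S''(u)$ is bounded from $L^2$ to $H^{-2}$ and, after subtracting $1-\Delta$, from $L^2$ to $H^{-1}$. It follows that $-H'\gtrsim\mathcal N^2$. Since $H\to0$, we get $\int_t^\infty\mathcal N^2\lesssim H(t)$.

If $K\leq1$, the \L ojasiewicz inequality for $\cE$, or the nondegeneracy of $0$, gives $H\lesssim\mathcal N^{1+\eta}$. Then $\mathcal N$ is integrable. So $u(t)$ converges in $L^2$, and therefore in $H^1$ by \eqref{res}.

Let $K\geq2$. Applying Theorem \ref{key} along arbitrary sequences of times, we find $M$ such that for large $t$,
\begin{align*}
\mathcal N\geq D^{-M}e^{-2D},\quad H\lesssim\mathcal N(\log\mathcal N)^2.
\end{align*}
Hence $-H'\gtrsim H^2(\log H)^{-4}$ and $H\lesssim(\log t)^4/t$. Since $E(\vec u(t))-S_\infty\lesssim\int_t^\infty\mathcal N^2$, the second estimate in \eqref{rates} follows.

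For the first one, choose $\eta>0$ such that $\|u(t')-u(t)\|_{L^2}\leq\eta$ implies $D(t')\leq D(t)+1$ for large $t$ and $t'$. As long as this holds, $\mathcal N(t')\gtrsim D(t)^{-M}e^{-2D(t)}$. Since $\mathcal N\to0$, there is a first time $t'>t$ at which the $L^2$ distance equals $\eta$. Therefore
\begin{align*}
\frac{(\log t)^4}t\gtrsim\int_t^{t'}\mathcal N^2\gtrsim D(t)^{-M}e^{-2D(t)}\int_t^{t'}\|\partial_tu\|_{L^2}\geq\eta D(t)^{-M}e^{-2D(t)}.
\end{align*}
This gives the first estimate in \eqref{rates}.
\end{proof}

\end{document}
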